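\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{OP}{Open Problem}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ftm}{f_{TM}}
\newcommand{\eps}{\varepsilon}

\newenvironment{proof}{\noindent\textsc{Proof}.}{\hfill$\boxtimes$\medskip}

\title{Differentiating an aperiodic series of zero entropy produces normal numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that all derivatives of the Thue-Morse function $\prod_{k\ge0}(1-z^{2^k})$ at $z=1/b$ are normal in base $b$, for every integer $b\ge2$. More generally, for an arbitrary bounded integer sequence $(u_n)$ of zero entropy we give a necessary and sufficient condition for the normality of $\sum nu_nb^{-n}$. If the sequence is uniformly recurrent, the condition is just the irrationality of $\sum u_nb^{-n}$. Further consequences are the normality in base $2$ of Erd\H{o}s's sum $\sum n\mu^2(n)2^{-n}$, and the normality in base $b$ of the Hecke-Mahler series $\sum\lfloor n\alpha\rfloor^2b^{-n}$ for every irrational $\alpha>0$.
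\end{abstract}

\section{Introduction}

Denote by $t_n\in\{0,1\}$ the parity of the sum of the binary digits of $n$. This is the Thue-Morse sequence, and its generating function is
$$
\ftm(z):=\sum_{n=0}^\infty(-1)^{t_n}z^n=\prod_{k=0}^\infty\bigl(1-z^{2^k}\bigr).
$$
It is the standard example of a Mahler function, and its derivatives are Mahler functions too.

A recurring question about the values of such functions is how closely they resemble almost all real numbers. Bugeaud~\cite{B2011} showed that $\ftm(1/b)$ has irrationality exponent $2$. Badziahin and Zorin~\cite{BZ} showed that $\ftm(1/2)$ is not badly approximable, and asked for which Mahler functions the same holds. In full generality, Adamczewski and Faverjon proved that a Mahler function with rational coefficients is rational or transcendental at $1/b$~\cite{AF2017}, and recently that its value is never a Liouville number or a $U$-number~\cite{AF2026}.

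Here we consider the best known property of almost all numbers. A real number $\eta$ is \emph{normal in base $b$} if each block of $\ell$ digits occurs in its $b$-ary expansion with frequency $b^{-\ell}$. Equivalently, the sequence $(b^n\eta)$ is uniformly distributed modulo~$1$. The number $\ftm(1/b)$ is visibly not normal. In $\ftm'(1/b)$, on the other hand, about $\log_b n$ terms overlap at the $n$th place, and the carries hide the digits.

\begin{problem}\label{pb}
Let $f(z)=\sum u_nz^n$, where $(u_n)$ is a bounded integer sequence of low complexity. When is $f'(1/b)$ normal in base $b$?
\end{problem}

The classical examples of normal numbers are tailored to be normal. They are concatenations, as in the work of Champernowne~\cite{Ch}, Copeland and Erd\H{o}s~\cite{CE} and Davenport and Erd\H{o}s~\cite{DE}, or lacunary series such as Stoneham's $\sum3^{-k}2^{-3^k}$ (see~\cite{BC}). The series in Problem~\ref{pb} have been studied mainly for irrationality and transcendence. Chen and Ruzsa~\cite{CR} proved Erd\H{o}s's conjecture that $\sum n\mu^2(n)2^{-n}$ is irrational. Wang~\cite{W} recently answered Erd\H{o}s's question on the irrationality of $\sum_{n\in S}n2^{-n}$ for infinite sets $S$ of density zero. The transcendence of the Hecke-Mahler series $\sum Q(\lfloor n\alpha+\rho\rfloor)b^{-n}$ is due to Loxton and van der Poorten~\cite{LvdP} for $\rho=0$, and to Luca, Ouaknine and Worrell~\cite{LOW} in general.

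We solve Problem~\ref{pb} for all \emph{deterministic} sequences (Definition~\ref{def_det}). This class contains every sequence with $e^{o(L)}$ factors of length $L$, in particular all automatic and Sturmian sequences. Put $\xi=\sum u_nb^{-n}$ and let $\|\cdot\|$ be the distance to the nearest integer. Theorem~\ref{th_poly} states that
\begin{equation}\label{intro_criterion}
\sum_{n=1}^\infty\frac{nu_n}{b^n}\ \text{ is normal in base $b$}
\iff
\begin{array}{c}
\text{for every $k\in\N$, the inequality}\\
\|kb^n\xi\|>1/n\ \text{ holds for almost all $n$.}
\end{array}
\end{equation}
``Almost all $n$'' always means outside a set of density zero. When this condition holds, the weight $n$ can be replaced by any non-constant integer polynomial.

The condition is easy to check in practice. From~\eqref{intro_criterion} and its extension, Theorem~\ref{th_main}, we deduce that for every $b\ge2$ the numbers
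$$
\prod_{k=0}^\infty\Bigl(1-\frac1{b^{2^k}}\Bigr)\cdot\sum_{k=0}^\infty\frac{2^k}{b^{2^k}-1},
\qquad
\sum_{n\ \mathrm{squarefree}}\frac{n}{b^n},
\qquad
\sum_{n=1}^\infty\frac{\lfloor n\sqrt2\rfloor^2}{b^n}
$$
are normal in base $b$ (Corollaries~\ref{cor_tm}, \ref{cor_sqfree} and~\ref{cor_hm}). The first of them is $-\ftm'(1/b)/b$.

The idea of the proof is as follows. If $\eta=\sum nu_nb^{-n}$, then
$$
b^n\eta\equiv P_n(n)\pmod 1,\qquad\text{where }\ P_n(T)=\sum_{j\ge1}(T+j)u_{n+j}b^{-j}.
$$
Both the polynomial and its argument vary with $n$, and we know nothing about how they are correlated. We attach to each $n$ a length $s$, which measures how far $P_n$ is from rational polynomials with small denominators. If we freeze the polynomial and vary the argument, then the first $s$ digits of the fractional part have the wrong statistics for a proportion at most $b^{-cs}$ of the arguments. On the other hand, zero entropy leaves only $b^{o(s)}$ essentially different polynomials with a given $s$. So we can afford to add up the exceptions over all of them.

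Playing an exponentially small exceptional set against a subexponential count goes back to Copeland and Erd\H{o}s~\cite{CE}, and the use of Weyl sums for digits to Davenport and Erd\H{o}s~\cite{DE}. Letting the length $s$ depend on the position frees us from any quantitative hypothesis, and this is why the result is an equivalence.

\paragraph{Generalizations.} Theorem~\ref{th_main} treats series $\sum U_n(w_n)b^{-n}$, where the $U_n$ are polynomials and $w_n$ is a weight such as $n$, $\lfloor n\alpha+\rho\rfloor$ or $\lfloor\sqrt n\rfloor$. Our method concerns only the base in which the series is written. It says nothing about continued fractions, so it does not answer the questions of~\cite{BZ} on bad approximability. We single out the following.

\begin{OP}
Is $\ftm'(1/2)$ normal in base $3$? Are its partial quotients unbounded?
\end{OP}

\section{General facts}

Throughout the paper $b\ge2$ is an integer and $\N=\{1,2,\dots\}$. The following notion is that of a completely deterministic sequence, studied by Weiss~\cite{We} and Rauzy~\cite{R}.

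\begin{definition}\label{def_det}
A sequence $(v_n)_{n\in\N}$ with finitely many values is \emph{deterministic} if for every $\eps>0$ there are $L\in\N$ and a set $W$ of at most $e^{\eps L}$ words of length $L$ such that the set $\{n:\ v_nv_{n+1}\dots v_{n+L-1}\notin W\}$ has upper density less than $\eps$.
\end{definition}

We need to control words of all large lengths at once. This is done by a covering argument familiar from ergodic theory.

\begin{lemma}\label{lem_typical}
Let $(v_n)$ be deterministic and let $\eps>0$. There is $m_0$ with the following property. For every large $N$ there is a set $G\subset\{1,\dots,N\}$ with $\#G\ge(1-\eps)N$ such that
$$
\#\{v_{n+1}\dots v_{n+m}:\ n\in G\}\le b^{\eps m}\qquad\text{for all } m\ge m_0 .
$$
\end{lemma}

\begin{proof}
Let $0<\gamma<\min(\eps,1)/2$. Take $L$ and $W$ from Definition~\ref{def_det} with $\gamma^2$ in place of $\eps$, and let $B$ be the exceptional set of indices. Let $G$ consist of those $n\le N$ for which
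\begin{equation}\label{eq_maximal}
\#\bigl(B\cap(n,n+m]\bigr)\le\gamma m\qquad\text{for all } m\in\N .
\end{equation}
If $N$ is large and $m\ge N$, the left hand side is at most $2\gamma^2m\le\gamma m$. So~\eqref{eq_maximal} can fail only for $m<N$.

Take the least $n_1\notin G$ and a length $m_1$ violating~\eqref{eq_maximal}. Then take the least $n_2\ge n_1+m_1$ outside $G$, and continue while $n_i\le N$. The intervals $[n_i,n_i+m_i)$ cover $\{1,\dots,N\}\setminus G$, and the intervals $(n_i,n_i+m_i]$ are disjoint subsets of $[1,2N]$. Hence
$$
N-\#G\le\sum_i m_i\le\gamma^{-1}\#\bigl(B\cap[1,2N]\bigr)\le2\gamma N\le\eps N .
$$

For $n\in G$, read the word $v_{n+1}\dots v_{n+m}$ from left to right. At an index in $B$, record one letter and advance by $1$. At an index outside $B$, record the word of $W$ which starts there and advance by $L$. We record at most $\gamma m$ single letters and at most $m/L+1$ words. These records, together with the positions of the single letters, determine the whole word. If $(v_n)$ takes $r$ values, the number of possibilities is at most
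$$
r^{\gamma m}\,e^{\gamma^2(m+L)}\sum_{i\le\gamma m}\binom mi .
$$
This is at most $b^{\eps m}$ if $\gamma$ is small enough and $m\ge m_0$.
\end{proof}

\begin{notation}
Fix $d\in\N$. For $P(T)=\sum_{i=0}^d\theta_iT^i\in\R[T]$ and $X\in\N$ we put
$$
|P|_X:=\max_{1\le i\le d}X^i|\theta_i|,\qquad
\|P\|_X:=\max_{1\le i\le d}X^i\|\theta_i\|,\qquad
R_X(P):=\min_{k\in\N}\max\bigl(k,\|kP\|_X\bigr).
$$
None of these quantities involves the constant term.
\end{notation}

By the binomial formula,
\begin{equation}\label{eq_shift}
|P(T+a)|_X\le2^{d+1}|P|_X\qquad\text{for } |a|\le X .
\end{equation}

We use Weyl's inequality in the following standard form. It follows from~\cite[Proposition~4.3]{GT}, after passing from the basis $\binom Ti$ used there to the basis $T^i$.

\begin{proposition}\label{prop_weyl}
There is $A_0=A_0(d)\in\N$ such that, for $0<\lambda<1/2$, $X\in\N$ and $\deg P\le d$,
$$
\Bigl|\frac1X\sum_{x=1}^Xe^{2\pi iP(x)}\Bigr|\ge\lambda
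\quad\Longrightarrow\quad R_X(P)\le\lambda^{-A_0}.
$$
\end{proposition}

From now on $A:=2A_0+2$.

\begin{lemma}\label{lem_arc}
Let $s\in\N$ and $R_X(P)\ge b^{As}$. Then every arc of $\R/\Z$ of length at most $3b^{-s}$ contains $P(x)$ for $O(Xb^{-s})$ integers $x\in[1,X]$. The implied constant depends only on $b$.
\end{lemma}

\begin{proof}
By definition $R_X(P)\le hR_X(hP)$ for $h\in\N$. So $R_X(hP)>b^{2A_0s}$ for $h\le b^s$. By Proposition~\ref{prop_weyl}, the average of $e^{2\pi ihP(x)}$ has modulus less than $b^{-2s}$ for these $h$. The Erd\H{o}s-Tur\'an inequality then bounds the discrepancy of $P(1),\dots,P(X)$ by $O(b^{-s}+sb^{-2s})=O(b^{-s})$.
\end{proof}

Finally, let $J=[ab^{-\ell},(a+1)b^{-\ell})\subset\R/\Z$ be a $b$-adic interval and put
\begin{equation}\label{def_D}
D_s(y):=\sum_{j=0}^{s-1}\bigl(\mathbf 1_J(b^jy)-b^{-\ell}\bigr).
\end{equation}
A number $y$ is normal in base $b$ if and only if $D_s(y)=o(s)$ for every such $J$.

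\begin{lemma}\label{lem_deviation}
For every $J$ and $\sigma>0$ there are $c,C>0$ such that, for all $s\in\N$, the set $\{y\in\R/\Z:\ |D_s(y)|>\sigma s\}$ is covered by at most $Cb^{(1-c)s}$ arcs of length $b^{-s}$.
\end{lemma}

\begin{proof}
The terms of~\eqref{def_D} with $j$ in a fixed class modulo $\ell$ are bounded, centred and independent with respect to Lebesgue measure. By Hoeffding's inequality the set has measure $O(b^{-cs})$ for some $c>0$. It is a union of $b$-adic intervals of length $b^{-s-\ell}$, and the claim follows.
\end{proof}

\section{Tails of the weighted series}\label{sec_tails}

In this section and the next we fix the following data.

\begin{definition}\label{def_weight}
A \emph{weight} is a non-decreasing unbounded sequence of integers $(w_n)_{n\ge0}$ with $w_1\ge1$ and bounded differences, such that for some constant $K$
\begin{equation}\label{eq_mult}
\#\{1\le n\le N:\ w_n=x\}\le KN/w_N\qquad\text{for all } x,N\in\N .
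\end{equation}
\end{definition}

Let $(w_n)$ be a weight, and let $U_n\in\Z[T]$, $n\in\N$, be polynomials of degree at most $d$. We assume that the sequence of pairs
$$
v_n:=(U_n,\ w_n-w_{n-1})
$$
takes finitely many values and is deterministic. We study the number $\eta$ and its \emph{tail polynomials} $P_n$, given by
\begin{equation}\label{def_eta}
\eta:=\sum_{n=1}^\infty\frac{U_n(w_n)}{b^n},\qquad
P_n(T):=\sum_{j=1}^\infty\frac{U_{n+j}(T+w_{n+j}-w_n)}{b^j}.
\end{equation}
Directly from these definitions,
\begin{gather}
b^n\eta\equiv P_n(w_n)\pmod1,\label{eq_orbit}\\
b^jP_n(T)-P_{n+j}(T+w_{n+j}-w_n)\in\Z[T].\label{eq_recurrence}
\end{gather}
The coefficients of $U_{n+j}(T+w_{n+j}-w_n)$ are $O(j^d)$ and depend only on $v_{n+1},\dots,v_{n+j}$. Summing over $j>m$ we obtain the following.

\begin{lemma}\label{lem_local}
There is a constant $C_1$ such that, if $v_{n+1}\dots v_{n+m}=v_{n'+1}\dots v_{n'+m}$, then all coefficients of $P_n-P_{n'}$ are at most $C_1b^{-m/2}$ in absolute value.
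\end{lemma}

We consider the indices $n\le N$ for a large $N$, and we always write
$$
X:=w_N .
$$
Thus $X\to\infty$ and $X=O(N)$. Let $0<\delta\le1/10$. The awkward indices are those at which $P_n$ is close to a rational polynomial, but not close enough to be replaced by it.

\begin{definition}\label{def_trans}
An index $n\le N$ is \emph{transitional} if there is a positive integer $k\le X^\delta$ with
$$
X^{-\delta}<\|kP_n\|_X\le X^\delta .
$$
\end{definition}

By~\eqref{eq_recurrence}, the distance to a rational polynomial is multiplied by about $b$ at each step. So it passes through this range quickly.

\begin{lemma}\label{lem_trans}
If $N$ is large, there are at most $7\delta N$ transitional indices.
\end{lemma}

\begin{proof}
Suppose that $n$ and $n+j$ are transitional, with multipliers $k$ and $k'$, and that $1\le b^j\le X^{1/2}$. Write $kP_n=I+E$ and $k'P_{n+j}=I'+E'$, where $I,I'\in\Z[T]$ and both $|E|_X$ and $|E'|_X$ lie in $(X^{-\delta},X^\delta]$. Put $a=w_{n+j}-w_n\in[0,X]$. By~\eqref{eq_recurrence}, the polynomial
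$$
F(T):=k'b^jE(T)-kE'(T+a)
$$
has integer coefficients. By~\eqref{eq_shift},
$$
|F|_X\le X^{1/2+2\delta}+2^{d+1}X^{2\delta}<X
$$
for large $N$. Hence $F$ is constant. It follows that
$$
b^jX^{-\delta}\le k'b^j|E|_X=k\,|E'(T+a)|_X\le2^{d+1}X^{2\delta},
$$
and so $j\le3\delta\log_bX+d+1$.

Thus any $\lfloor\frac12\log_bX\rfloor$ consecutive indices include at most $3\delta\log_bX+d+2$ transitional ones. Their total number is at most $(6\delta+o(1))N$.
\end{proof}

We can now define the length attached to an index $n\le N$:
$$
s(n):=\Bigl\lfloor\frac1A\log_b\min\bigl(R_X(P_n),X^\delta\bigr)\Bigr\rfloor .
$$
If $s(n)=s\ge1$, then
\begin{equation}\label{eq_s}
b^{As}\le\min\bigl(R_X(P_n),X^\delta\bigr)<b^{2As}.
\end{equation}
The first inequality allows us to apply Lemma~\ref{lem_arc} to $P_n$. The second one leads to the key lemma: $O(s)$ letters determine $P_n$ on the whole of $[1,X]$ to within $b^{-s}$, even when $s$ is much smaller than $\log X$.

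\begin{lemma}\label{lem_key}
Let $M:=\lceil4Ad/\delta\rceil+4$. There is $s_1\in\N$, independent of $N$, with the following property. Suppose that $n,n'\le N$ are not transitional, that $s(n)=s(n')=s\ge s_1$, and that $v_{n+1}\dots v_{n+Ms}=v_{n'+1}\dots v_{n'+Ms}$. Then
$$
|P_n(x)-P_{n'}(x)|\le b^{-s}\qquad\text{for } 1\le x\le X .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_local}, the coefficients $\theta_i$ of $P_n$ and $\theta_i'$ of $P_{n'}$ satisfy
$$
|\theta_i-\theta_i'|\le\tau:=C_1b^{-(2Ad/\delta+2)s},\qquad 0\le i\le d .
$$
Assume first that $X^\delta\le b^{2As}$. Then
$$
|P_n(x)-P_{n'}(x)|\le(d+1)\tau X^d\le(d+1)C_1b^{-2s},
$$
which is at most $b^{-s}$ for large $s$.

Now assume that $X^\delta>b^{2As}$. By~\eqref{eq_s}, there are positive integers $k,k'<b^{2As}$ such that $\|kP_n\|_X$ and $\|k'P_{n'}\|_X$ are less than $b^{2As}<X^\delta$. Since $n$ and $n'$ are not transitional, both quantities are in fact at most $X^{-\delta}$. So there are integers $a_i,a_i'$ with
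$$
\Bigl|\theta_i-\frac{a_i}k\Bigr|\le X^{-i-\delta},\qquad
\Bigl|\theta'_i-\frac{a'_i}{k'}\Bigr|\le X^{-i-\delta},\qquad 1\le i\le d .
$$
As $\delta\le1/10$, we get for large $s$
$$
\Bigl|\frac{a_i}k-\frac{a'_i}{k'}\Bigr|\le\tau+\frac2X\le(C_1+2)b^{-20As}<b^{-4As}<\frac1{kk'} .
$$
Hence the two fractions coincide, and $|\theta_i-\theta_i'|\le2X^{-i-\delta}$ for $1\le i\le d$. Therefore
$$
|P_n(x)-P_{n'}(x)|\le\tau+2dX^{-\delta}\le\tau+2db^{-2As},
$$
which is again at most $b^{-s}$ for large $s$.
\end{proof}

\section{Normality of the weighted series}

\begin{theorem}\label{th_main}
Let $(w_n)$ be a weight, and let $U_n\in\Z[T]$ be polynomials of degree at most $d$ such that the sequence $(U_n,\,w_n-w_{n-1})$ takes finitely many values and is deterministic. Define $\eta$ and $P_n$ by~\eqref{def_eta}. Then $\eta$ is normal in base $b$ if and only if, for every $k\in\N$,
\begin{equation}\label{eq_condition}
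\|kP_n\|_{w_n}>1\qquad\text{for almost all } n .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Sufficiency.} Fix a $b$-adic interval $J$ of length $b^{-\ell}$ and a number $0<\sigma\le1/10$. We choose the parameters in the following order:
\begin{itemize}
\item $c$ is given by Lemma~\ref{lem_deviation};
\item $\delta:=\sigma$, and $M$, $s_1$ are given by Lemma~\ref{lem_key};
\item $\eps:=\min(\sigma,c/(2M))$, and $m_0$ is given by Lemma~\ref{lem_typical};
\item $s_0\ge\max(s_1,m_0)$ is a large constant, specified below.
\end{itemize}
Let $N$ be large and let $G$ be the set from Lemma~\ref{lem_typical}. Call $n\le N$ \emph{regular} if $n\in G$, $n$ is not transitional and $s(n)\ge s_0$.

First we count the indices which are not regular. Suppose that $s(n)<s_0$ and $n$ is not transitional. For large $N$ we have $X^\delta>b^{As_0}$, so there is $k<b^{As_0}$ with $\|kP_n\|_X<b^{As_0}<X^\delta$. As $n$ is not transitional,
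$$
\|kP_n\|_{w_n}\le\|kP_n\|_X\le X^{-\delta}\le1 .
$$
There are boundedly many values of $k$, so by~\eqref{eq_condition} this happens for $o(N)$ indices. By Lemmas~\ref{lem_typical} and~\ref{lem_trans}, at most $9\sigma N$ indices are not regular.

Next, call a regular index $n$ \emph{bad} if $|D_{s(n)}(b^n\eta)|>\sigma s(n)$. Fix $s\ge s_0$. Divide the regular indices with $s(n)=s$ into classes according to the word $v_{n+1}\dots v_{n+Ms}$. By Lemma~\ref{lem_typical} there are at most $b^{\eps Ms}\le b^{cs/2}$ classes.

Take one class, and let $P$ be the tail polynomial of one of its members. By~\eqref{eq_orbit} and Lemma~\ref{lem_key},
$$
\|b^n\eta-P(w_n)\|\le b^{-s}
$$
for all $n$ in the class. If $n$ is bad, then by Lemma~\ref{lem_deviation} the point $P(w_n)$ lies in a fixed union of $O(b^{(1-c)s})$ arcs of length at most $3b^{-s}$. By~\eqref{eq_s} we have $R_X(P)\ge b^{As}$. So Lemma~\ref{lem_arc} leaves $O(Xb^{-cs})$ possible values of $w_n$, and~\eqref{eq_mult} leaves $O(Nb^{-cs})$ possible values of $n$.

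Summing over the classes and over $s$, the number of bad indices is
$$
O\Bigl(N\sum_{s\ge s_0}b^{-cs/2}\Bigr),
$$
where the implied constant depends neither on $s_0$ nor on $N$. We choose $s_0$ so large that this is at most $\sigma N$.

Finally we run through $1,\dots,N$ from left to right. At an index $n$ which is regular and not bad, we cut out the block $n,\dots,n+s(n)-1$ and move to $n+s(n)$. At any other index we move to $n+1$. There are at most $10\sigma N$ moves of the second kind. Each block contributes at most $\sigma$ times its length to the sum below, and the last block goes beyond $N$ by $O(\log N)$. Hence
$$
\Bigl|\sum_{n=1}^N\bigl(\mathbf 1_J(b^n\eta)-b^{-\ell}\bigr)\Bigr|\le11\sigma N+O(\log N).
$$
Since $\sigma$ and $J$ are arbitrary, $\eta$ is normal in base $b$.

\medskip
\emph{Necessity.} Suppose that~\eqref{eq_condition} fails for some $k$. Then there is $0<\beta<1/4$ such that, for infinitely many $N$, at least $4\beta N$ indices $n\le N$ satisfy $\|kP_n\|_{w_n}\le1$. Put $\delta=\beta/7$ and $\eps=\beta$. From these indices we discard the transitional ones, those outside $G$, and those with $w_n<X^{1-\delta/d}$. By~\eqref{eq_mult} there are $o(N)$ indices of the last kind. So for large $N$ at least $\beta N$ indices remain.

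A remaining index satisfies $\|kP_n\|_X\le(X/w_n)^d\le X^\delta$. It is not transitional, so $\|kP_n\|_X\le X^{-\delta}$. By~\eqref{eq_orbit}, the number $b^n\eta$ is then within $dX^{-\delta}$ of the set $P_n(0)+\frac1k\Z$.

Fix $m\ge m_0$. By Lemmas~\ref{lem_typical} and~\ref{lem_local}, for large $N$ all these points $b^n\eta$ lie in a union of at most $kb^{m/4}$ arcs of length $4C_1b^{-m/2}$. If $m$ is large enough, the total length of the arcs is less than $\beta/2$. Their number is bounded independently of $N$, and they contain at least $\beta N$ of the points $b\eta,\dots,b^N\eta$. So the discrepancy of $(b^n\eta)$ does not tend to zero, and $\eta$ is not normal.
\end{proof}

\section{The Thue-Morse function and other series}

We first specialize to the weight $w_n=n$. This gives the answer to Problem~\ref{pb}.

\begin{theorem}\label{th_poly}
Let $(u_n)$ be a deterministic sequence of integers. Put $f(z)=\sum_{n\ge1}u_nz^n$ and $\xi=f(1/b)$. The following are equivalent.
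\begin{enumerate}
\item For every $k\in\N$ one has $\|kb^n\xi\|>1/n$ for almost all $n$.
\item The number $\sum Q(n)u_nb^{-n}$ is normal in base $b$ for every non-constant $Q\in\Z[T]$.
\item For every $d\in\N$ the numbers $f'(1/b),\dots,f^{(d)}(1/b)$ are jointly normal in base $b$, that is, the sequence $\bigl(b^nf'(1/b),\dots,b^nf^{(d)}(1/b)\bigr)$ is uniformly distributed in $(\R/\Z)^d$.
\item The number $f'(1/b)=b\sum nu_nb^{-n}$ is normal in base $b$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $w_n=n$ and $U_n=u_nQ$, where $Q$ has degree $d\ge1$ and leading coefficient $q$. The coefficient of $T^d$ in $P_n$ is
$$
q\sum_{j\ge1}u_{n+j}b^{-j}\equiv qb^n\xi\pmod 1 .
$$
Hence $\|kP_n\|_n\ge n\|kqb^n\xi\|$, with equality when $Q=T$. Theorem~\ref{th_main} gives $1\Rightarrow2$ and $4\Rightarrow1$.

Every non-trivial integer combination of $f'(1/b),\dots,f^{(d)}(1/b)$ has the form $\sum Q(n)u_nb^{-n}$ with a non-constant $Q\in\Z[T]$. So $2\Rightarrow3$ by Weyl's criterion. The implication $3\Rightarrow4$ is trivial.
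\end{proof}

Recall that a sequence is \emph{uniformly recurrent} if each of its factors reappears with bounded gaps.

\begin{corollary}\label{cor_minimal}
Let $(u_n)$ be a deterministic and uniformly recurrent sequence of integers. Then conditions 1--4 of Theorem~\ref{th_poly} hold if and only if $f(1/b)$ is irrational.
\end{corollary}

\begin{proof}
If $\xi=f(1/b)$ is rational, then condition 1 fails. Suppose that $\xi$ is irrational. The orbit closure of $(u_n)$ under the shift is minimal. The continuous map $(y_j)\mapsto\sum y_jb^{-j}\bmod1$ sends it onto the closure $Y$ of $\{b^n\xi: n\ge0\}$ in $\R/\Z$, and turns the shift into multiplication by $b$. So every orbit in $Y$ is dense in $Y$.

If $Y$ contained a rational point, it would be finite and $\xi$ would be rational. Hence the compact set $Y$ misses $\frac1k\Z/\Z$, that is,
\begin{equation}\label{eq_inf}
\inf_{n\ge0}\|kb^n\xi\|>0\qquad\text{for every } k\in\N .
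\end{equation}
This implies condition 1.
\end{proof}

A sequence with two values which is not eventually periodic gives an irrational $f(1/b)$ for every $b$. Fixed points of primitive substitutions and Sturmian sequences are uniformly recurrent and have $O(L)$ factors of length $L$ (see~\cite[Chapter~10]{AS}). So Corollary~\ref{cor_minimal} applies to all of them, and in particular to the Thue-Morse sequence.

\begin{corollary}\label{cor_tm}
For all integers $b\ge2$ and $d\ge1$, the numbers $\ftm'(1/b),\dots,\ftm^{(d)}(1/b)$ are jointly normal in base $b$.
\end{corollary}

The next example is not uniformly recurrent, and it has exponentially many factors. It needs the full generality of Definition~\ref{def_det}.

\begin{corollary}\label{cor_sqfree}
For every $b\ge2$ and every non-constant $Q\in\Z[T]$, the number $\sum Q(n)\mu^2(n)b^{-n}$ is normal in base $b$.
\end{corollary}

\begin{proof}
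For $y\in\N$, the sequence $\mu^2$ differs from a periodic sequence on a set of upper density at most $\sum_{p>y}p^{-2}\le1/y$. Let $0<\gamma<1/2$. By Markov's inequality, outside a set of $n$ of upper density at most $1/(\gamma y)$, the word of length $L$ starting at $n$ differs in at most $\gamma L$ places from one of $O_y(1)$ words. This leaves $O_y\bigl(\sum_{i\le\gamma L}\binom Li\bigr)$ words. Taking $\gamma$ small, then $y$ large and then $L$ large, we see that $\mu^2$ is deterministic.

We check condition 1 of Theorem~\ref{th_poly}. The $b$-ary digits of $\xi$ are the numbers $\mu^2(n)$. Fix $k$ and a large $m$. If $n\ge b^m$ and $\|kb^n\xi\|\le1/n$, then $\mu^2(n+1)\dots\mu^2(n+m)$ belongs to a fixed list of at most $3k$ words.

Among $n+1,\dots,n+m$, at most $m\sum_pp^{-2}+m/50\le0.48m$ integers are divisible by the square of a prime $p\le m/50$. The number of those divisible by the square of a larger prime is $O(1)$ on average over $n$. So the indices $n$ whose word has fewer than $m/2$ ones have upper density $O(1/m)$.

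Now fix a word with at least $m/2$ ones. For a prime $p\le\sqrt m$, the positions of the ones meet at least $p^2/4$ classes modulo $p^2$. Each of these classes excludes one value of $n$ modulo $p^2$. By the Chinese remainder theorem, the word occurs with upper density at most $(3/4)^{\pi(\sqrt m)}$.

Thus the set of $n$ with $\|kb^n\xi\|\le1/n$ has upper density at most
$$
O(1/m)+3k(3/4)^{\pi(\sqrt m)} .
$$
It remains to let $m\to\infty$.
\end{proof}

In the last application the polynomials $U_n$ do not depend on $n$, and the aperiodicity comes from the weight. No Diophantine condition on $\alpha$ is required.

\begin{corollary}\label{cor_hm}
Let $\alpha>0$ be irrational, let $\rho\in\R$, and let $Q\in\Z[T]$ have degree $d\ge2$. Then $\sum_{n\ge1}Q(\lfloor n\alpha+\rho\rfloor)b^{-n}$ is normal in base $b$ for every $b\ge2$.
\end{corollary}

\begin{proof}
After shifting $\rho$ and the argument of $Q$ by an integer, we may assume that $\rho\ge1$. Then $w_n=\lfloor n\alpha+\rho\rfloor$ is a weight. Its differences $\Delta_n=w_n-w_{n-1}$ form a Sturmian sequence on two consecutive integers. So $\xi:=\sum\Delta_nb^{-n}$ is irrational and satisfies~\eqref{eq_inf}.

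Take $U_n=Q=q_dT^d+q_{d-1}T^{d-1}+\dots$. The coefficient of $T^{d-1}$ in $P_n$ is
$$
\theta(n)=\sum_{j\ge1}\frac{q_{d-1}+dq_d(w_{n+j}-w_n)}{b^j}
=\frac{q_{d-1}}{b-1}+\frac{dq_db}{b-1}\sum_{j\ge1}\frac{\Delta_{n+j}}{b^j}.
$$
Hence $(b-1)\|k\theta(n)\|\ge\|kdq_db^{n+1}\xi\|$, and this is bounded away from zero. Since $d-1\ge1$, we get $\|kP_n\|_{w_n}\ge w_n\|k\theta(n)\|\to\infty$. Now Theorem~\ref{th_main} applies.
\end{proof}

The assumption $d\ge2$ is necessary. For $d=1$ the coefficient of $T$ in $P_n$ is $q_1/(b-1)$, so~\eqref{eq_condition} fails for $k=b-1$ and the sum is not normal.

\medskip
{\bf Remark.} The weight may grow more slowly than $n$. For $0<\kappa<1$ the sequence $\lfloor n^\kappa\rfloor$ is a weight whose differences vanish for almost all $n$. Theorem~\ref{th_main} and~\eqref{eq_inf} then show that $\sum\lfloor n^\kappa\rfloor u_nb^{-n}$ is normal in base $b$, whenever $(u_n)$ is as in Corollary~\ref{cor_minimal} and $\sum u_nb^{-n}$ is irrational.

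\end{document}
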